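\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.75cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Build}{\mathsf{Build}}

\title{Chords of cycles and the inverse Ackermann function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many edges force an $n$-vertex graph to contain a cycle with at least as many chords as vertices? We prove that the answer is $n\,\alpha(n)^{\Theta(1)}$, where $\alpha$ is the inverse Ackermann function. In particular, linearly many edges do not suffice, which settles a problem going back to Chen, Erd\H{o}s and Staton [\emph{JCTB}, 1996]. Our upper bound improves the bound $O(n\log^8n)$ of Dragani\'c, Methuku, Munh\'a Correia and Sudakov.

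We also show that regular graphs behave differently. Every regular graph of large constant degree has disjoint cycles whose vertex sets span almost all of its edges.
\end{abstract}

\section{Introduction}
Expanders and random walks are among the main tools for finding cycles in sparse graphs. A typical argument passes to an expanding subgraph and follows a random walk for as long as it avoids itself. This needs the degree to be large compared with the mixing time, so it gives nothing for graphs of constant degree. For example, Pak~\cite{Pak} found a path of length $n/(16\tau)$ in every $D$-regular $n$-vertex graph with mixing time $\tau$, provided that $D>8\tau^2$. Chakraborti, Kim, Kim, Kim and Liu~\cite{CKKKL} removed the condition on $D$, and needed only a positive fraction of the starting vertices to mix well. Instead of following a walk, they showed that the poorly expanding part of the graph is small, and deleted it.

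The same barrier appears when one asks for a dense cycle rather than a long one. A \emph{chord} of a cycle is an edge that joins two of its vertices and does not belong to it. Let $f(n)$ be the largest number of edges in an $n$-vertex graph in which every cycle has fewer chords than vertices. The following problem goes back to Chen, Erd\H{o}s and Staton~\cite{CES}, and is number 642 in Bloom's list of Erd\H{o}s problems~\cite{Bloom}.

\begin{problem}\label{prob}
Is $f(n)=O(n)$?
\end{problem}

It was shown in~\cite{CES} that $f(n)=O(n^{3/2})$. Using self-avoiding random walks in expanders, Dragani\'c, Methuku, Munh\'a Correia and Sudakov~\cite{DMMS} proved $f(n)=O(n\log^8n)$, which is the best bound known to us. Dragani\'c and Gir\~ao~\cite{DG} gave evidence for a positive answer: a large constant minimum degree forces, for some $\ell$, a cycle of length $\ell$ with $\ell/(\log \ell)^{O(1)}$ chords.

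We show that the answer to Problem~\ref{prob} is negative, but that it fails by no more than a power of the inverse Ackermann function $\alpha(n)$, which is defined in Section~\ref{sec:prelim}.

\subsection{Cycles with many chords}
Our first result replaces the logarithm in the upper bound by $\alpha(n)$.

\begin{theorem}\label{thm:upper}
Let $K$ be a positive integer. Every $n$-vertex graph with average degree at least $4(10^6K\alpha(n))^{200}$ contains a cycle $C$ whose vertex set spans at least $K|C|$ edges.
\end{theorem}

Our second result shows that the dependence on $\alpha(n)$ is necessary, even if we only ask for a small linear number of chords.

\begin{theorem}\label{thm:lower}
There is a constant $C_0$ such that the following holds for all integers $h\ge2$ and $n$ with $\alpha(n)\ge C_0h\log h$. There is an $n$-vertex bipartite graph with at least $hn/4$ edges in which every cycle $C$ has at most $|C|/h$ chords.
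\end{theorem}

Hence the bound of~\cite{DG} cannot be raised to $c\ell$ for any constant $c>0$. Taking $K=2$ in Theorem~\ref{thm:upper} and the largest possible $h$ in Theorem~\ref{thm:lower} settles Problem~\ref{prob}.

\begin{cor}
There are constants $c_1,c_2>0$ such that for all large $n$,
\[
c_1\,n\,\frac{\alpha(n)}{\log\alpha(n)}\le f(n)\le c_2\,n\,\alpha(n)^{200}.
\]
\end{cor}

We have not optimised the exponent $200$, and we do not determine the correct exponent.

\subsection{Regular graphs and well-mixing vertices}
The graphs of Theorem~\ref{thm:lower} are very irregular, and they have to be. For regular graphs we get a positive answer with asymptotically the largest possible number of chords.

\begin{theorem}\label{thm:regular}
Every $D$-regular $n$-vertex graph has a family of vertex-disjoint cycles such that all but $O(D^{5/6}n)$ edges have both ends on the same cycle. In particular, if $D$ is large, then some cycle $C$ has at least $(1/2-O(D^{-1/6}))D|C|$ chords.
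\end{theorem}

Combined with the walk counting of~\cite{CKKKL}, this makes the cycle found there almost spanning once the degree is large. Write $Q_v^\tau$ for the distribution after $\tau\ge1$ steps of the simple random walk from $v$, write $U$ for the uniform distribution, and write $\|\cdot\|$ for total variation distance.

\begin{cor}\label{cor:mix}
Suppose that $\|Q_v^\tau-U\|<\delta$ for at least $\epsilon n$ vertices $v$ of a $D$-regular $n$-vertex graph, where $D\ge2$. Then the graph has a cycle of length at least $\big(1-\delta-O(\tau\epsilon^{-1}D^{-1/6})\big)n$.
\end{cor}

When $D$ is at least a large power of $\log n$, almost spanning and Hamilton cycles in regular expanders are known from the work of Letzter, Methuku and Sudakov~\cite{LMS} and of Brada\v{c} and Janzer~\cite{BJ}. The point of Theorem~\ref{thm:regular} is that $D$ need not grow with $n$.

\subsection{Non-expanding cycles and layers of bad sets}
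To prove Theorem~\ref{thm:upper}, we keep a dense subgraph that is covered by disjoint cycles, apart from a few vertices of high degree called hubs, and we make the cycles heavier one scale at a time. Short cycles that send many edges to other cycles can be merged at little cost. What remains is a collection of short cycles that do not expand, except into the hubs.

We treat these with two ideas that have analogues in~\cite{CKKKL}, although we use none of its theorems. The first is to isolate the non-expanding part and to give it up when it is small. The second is to control typical behaviour through successive layers of bad sets, each of which is small by double counting. We use the second idea when the non-expanding cycles are numerous, in order to join some of them through the hubs. The number of layers that we need is $\alpha(n)$, and this is the only reason why $n$ enters the bound. The way in which the layers produce Ackermann's function is familiar from the analysis of set union~\cite{Tarjan} and of interval chains~\cite{AKNSS}.

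For Theorem~\ref{thm:lower}, we build a graph in which such layers really occur. We start from the random construction of Pyber, R\"odl and Szemer\'edi~\cite{PRS}, in which each vertex of a large set chooses one neighbour in each of a sequence of rapidly shrinking sets. The new ingredient is a recursive schedule, under which the vertices that choose from the same set are far apart.

\medskip
\noindent\textbf{Organization.} Section~\ref{sec:prelim} collects definitions and tools. In Section~\ref{sec:merge} we merge short cycles and prove Theorem~\ref{thm:regular} and Corollary~\ref{cor:mix}. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}, which is independent of Sections~\ref{sec:merge} and~\ref{sec:upper}.

\section{Preliminaries}\label{sec:prelim}
Graphs are finite and simple unless called multigraphs, and disjoint means vertex-disjoint. We write $F^{(l)}$ for the $l$-th iterate of a function $F$. For integers $k,x\ge0$ and $n\ge1$, define
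\[
A_0(x)=x+1,\qquad A_{k+1}(x)=A_k^{(x+2)}(x),\qquad \alpha(n)=\min\{k:A_k(0)>n\}.
\]
Up to an additive constant, $\alpha$ is the usual inverse Ackermann function. The value $A_k(x)$ exceeds $x$ and is increasing in both $k$ and $x$. Moreover $A_1(x)=2x+2$, $A_2(x)\ge2^x$ and $A_{k+1}(x)\ge A_k(A_k(x))$. In particular $A_{k+1}(0)\ge2A_k(0)$, so $A_k(0)\ge 2^k$.

We quote three results. The last two are needed only for Theorem~\ref{thm:regular} and Corollary~\ref{cor:mix}.

\begin{theorem}[\cite{EG}]\label{EG}
Let $g\ge3$. An $n$-vertex graph with no cycle of length at least $g$ has at most $gn/2$ edges.
\end{theorem}

\begin{theorem}[\cite{CDGHMM}]\label{factor}
For $D\ge2$, the vertex set of a $D$-regular $n$-vertex graph can be partitioned into $O((n\log D)/D)$ cycles and single edges.
\end{theorem}

\begin{theorem}[\cite{BR}]\label{walks}
An $n$-vertex graph with average degree $d$ has at least $nd^\tau$ walks $v_0v_1\dots v_\tau$.
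\end{theorem}

We modify cycles by one operation. Let $\cC$ be a family of disjoint cycles in a graph $G$. An \emph{arc} is a path contained in one of them. Two disjoint arcs of the same cycle leave two possibly empty \emph{gaps} between them.

\begin{defn}
A \emph{circuit} is a cyclic sequence of $l\ge2$ disjoint \emph{nodes}, together with $l$ distinct edges of $G$ that join consecutive nodes and lie on no cycle of $\cC$. Each node is an arc or a single vertex outside the cycles, and at least one node is an arc. The two edges at an arc must meet it in different vertices. To \emph{splice} the circuit, add its $l$ edges to the cycles, and remove from each of its arcs the edges and inner vertices of the subpath between those two vertices.
\end{defn}

\begin{prop}\label{splice}
Splicing replaces the cycles that carry nodes by new disjoint cycles.
\begin{itemize}
\item[(a)] If no cycle carries two nodes, then there is exactly one new cycle.
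\item[(b)] Otherwise, every new cycle contains a gap between two nodes of the same old cycle.
\end{itemize}
\end{prop}

\begin{proof}
Every surviving vertex has degree two. An old cycle with one node becomes a path connecting the two edges of the circuit at that node, which gives (a). In case (b), follow a new cycle. It proceeds along the circuit until it reaches an old cycle with at least two nodes, and then it runs through a whole gap to the next node of that cycle.
\end{proof}

Our vertices will have non-negative weights $\omega(v)$. The weight of a subgraph is the sum of the weights of its vertices. To control case (b), we only use arcs that are well spaced.

\begin{prop}\label{arcs}
Let $L\ge w>0$, let $q=\lfloor 9L/w\rfloor$, and let $C$ be a cycle with $\omega(C)>w$. Then $C$ can be partitioned into at most $2\omega(C)/w$ arcs, each of which is a single vertex or has weight at most $w$. These arcs can be divided into $q$ classes so that both gaps between any two arcs of the same class have weight at least $L$.
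\end{prop}

\begin{proof}
Take such a partition with as few arcs as possible. It has at least two arcs, and any two consecutive arcs have total weight more than $w$. Summing over consecutive pairs bounds the number of arcs. A gap of weight less than $L$ contains at most $2L/w+1$ arcs. So each arc must be separated from at most $4L/w+4\le 8L/w$ others, and the classes can be assigned greedily.
\end{proof}

Given $L$, $w$ and a family of cycles, each of weight more than $w$, a \emph{selection} consists of the arcs of one class from each cycle. A \emph{random selection} chooses these classes uniformly and independently.

\section{Merging short cycles}\label{sec:merge}
The next lemma merges short cycles until those that remain barely expand.

\begin{lemma}\label{merge}
Let $\la\ge2$ and $\La>0$. Let $\cC$ be a family of disjoint cycles in $G$, and let $H$ be a subgraph of $G$ on their vertices. Suppose that $\deg_H(v)\le\omega(v)\le\La/\la^4$ for all these vertices, that every cycle has weight at least $\La$, and that the total weight is at most $W$. Call a cycle \emph{short} if its weight is less than $\la\La$. Then, by splicing, and removing vertices of total weight at most $2W/\la$, we can reach a family in which
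\begin{itemize}
\item[(i)] every cycle has weight at least $\La$, and there are no more short cycles than in $\cC$;
\item[(ii)] at most $36W/\la$ edges of $H$ join a short cycle to another cycle.
\end{itemize}
\end{lemma}

\begin{proof}
Put $L=\la\La$ and $w=\La/\la$, so that $q\le9\la^2$ in Proposition~\ref{arcs}. Suppose that $x$ edges of $H$ join a short cycle to another cycle in the current family. They contain a matching of size at least $x\la^4/(2\La)$. Take a random selection, and form the multigraph whose vertices are the selected arcs and whose edges are the matching edges between them. The expected number of edges is at least $x\la^4/(2\La q^2)$, and the expected number of vertices is at most $2W/(wq)$. If $x>36W/\la$, then the first number is larger than the second. So for some selection the multigraph has a cycle, possibly of length two. This is a circuit, and we splice it.

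Say that the circuit has $l$ nodes. The splicing removes weight at most $lw$. Every edge of the circuit meets a short cycle, and a short cycle carries at most one selected arc. Hence at least $l/2$ short cycles take part. In case (b) of Proposition~\ref{splice}, no new cycle is short. In case (a), the new cycle is at least as heavy as each of the $l$ old ones, because $\La\ge2w$. So it is short only if all $l$ old cycles were. In both cases (i) is preserved and the number of short cycles drops by at least $l/2$.

Repeat this until (ii) holds. There were at most $W/\La$ cycles at the start, so the total weight removed is at most $2wW/\La=2W/\la$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
We may assume that $D$ is large. Give every vertex weight $D$, and put $W=Dn$. Take the partition of Theorem~\ref{factor} and discard its parts with fewer than $D^{2/3}$ vertices. They meet $O(nD^{2/3}\log D)$ edges.

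Let $\la_i=2^iD^{1/6}$, $\La_0=D^{5/3}$ and $\La_{i+1}=\la_i\La_i$. Since $\la_i\ge16$, we have $D\le\La_i/\la_i^4$ for all $i$. At stage $i\ge0$, every remaining cycle has weight at least $\La_i$. Apply Lemma~\ref{merge} with $\la_i$, $\La_i$ and the subgraph induced on these cycles, and then set the short cycles aside. Eventually no cycle remains.

Consider an edge whose ends do not lie on the same final cycle. Either it meets a vertex that was discarded or removed, or it joined a short cycle to another cycle at the end of some stage. The number of such edges is at most $O(nD^{2/3}\log D)+\sum_i38W/\la_i=O(D^{5/6}n)$. The last assertion of the theorem follows by averaging.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mix}]
Take the cycles of Theorem~\ref{thm:regular}. The edges with both ends on the same cycle form a spanning subgraph $G'$ of average degree $(1-\beta)D$, where $\beta=O(D^{-1/6})$. By Theorem~\ref{walks}, a random walk of length $\tau$ from a uniform vertex uses only edges of $G'$ with probability at least $(1-\beta)^\tau\ge1-\beta\tau$. So for one of the given vertices $v$, the walk from $v$ leaves $G'$ with probability at most $\beta\tau/\epsilon$. We may assume that this is less than $1$. Then $v$ lies on one of the cycles, say $C$, and $|C|/n\ge Q_v^\tau(V(C))-\delta\ge1-\beta\tau/\epsilon-\delta$.
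\end{proof}

\section{Non-expanding cycles and hubs}\label{sec:upper}
Throughout this section, $G$, $n$ and $K$ are as in Theorem~\ref{thm:upper}, and $\la_0=10^6K\alpha(n)$. We first reduce the theorem to two lemmas. The first one finds disjoint cycles in a bipartite graph which have few neighbours compared with their total length.

\begin{lemma}\label{link}
Let $k,\sigma\ge1$ and $g\ge3$ be integers, and put $s=100\alpha(n)^2\sigma kg$. Let $\Gamma_1,\dots,\Gamma_k$ be bipartite graphs with the same parts $I\ne\varnothing$ and $B$, where $|B|\le\min\{n,\sigma|I|\}$. Write $N(\cdot)$ for neighbourhoods in their union. Then one of the following holds.
\begin{itemize}
\item[(i)] Some $p\in I$ has $|N(p)|\le s$.
\item[(ii)] Some $\Gamma_i$ contains a nonempty family of disjoint cycles, each of length at least $g$, such that the set $J$ of their vertices in $I$ satisfies $|N(J)|\le2s|J|$.
\end{itemize}
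\end{lemma}

The second lemma moves the following structure from one scale to the next.

\begin{defn}
Let $\cC$ be a family of disjoint cycles in $G$ with vertex set $S$, let $B\subseteq V(G)\setminus S$ be a set of \emph{hubs}, and let $H$ be a subgraph of $G$ on $S\cup B$. The edges of the cycles need not belong to $H$. The \emph{cost} of this triple at scale $\la$ is
\[
c_\la=K|S|+\la^{100}|\cC|+\la^{80}|B|.
\]
The triple is a \emph{$(\la,\rho)$-system} if $e(H)>\rho\,c_\la$, the set $B$ is independent in $H$, and every vertex of $S$ has at most $\la^{96}$ neighbours in $H$, of which at most $\la$ are hubs.
\end{defn}

\begin{lemma}\label{step}
Let $\la\ge\la_0$ and $3/2\le\rho\le2$, and suppose that $G$ has a $(\la,\rho)$-system. Then $G$ has a $\big(2^{1/100}\la,(1-107/\la)\rho\big)$-system, or a cycle $C$ whose vertex set spans at least $K|C|$ edges.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
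We begin by finding a $(\la,2)$-system for $\la=\la_0$. Put $d=\la^{200}$. The graph $G$ has a bipartite subgraph of minimum degree at least $d$. Let $Y$ be its smaller part. A random choice gives a colouring of $Y$ with two colours for which at least half of the vertices in the other part have at least $d/3$ neighbours of each colour. Let $I$ be the set of these vertices, and let $\Gamma_i$ consist of the edges from $I$ to colour $i$.

Apply Lemma~\ref{link} with $k=\sigma=2$ and $g=\la^{100}$. Here $s\le\la^{103}<d$, so (ii) holds, say in $\Gamma_1$. Let $\cC$ be the resulting family of cycles. Then $|S|=2|J|$ and $\la^{100}|\cC|\le2|J|$.

Put each vertex of colour $2$ in $N(J)$ into $B$ independently with probability $6\la/d$. The expected size of $B$ is at most $12\la^{-96}|J|$. Each vertex of $J$ has at least $2\la$ neighbours in $B$ in expectation, and at least $\la$ with probability at least $7/8$, by Chebyshev's inequality. By Markov's inequality, there is an outcome in which $|B|\le24\la^{-96}|J|$ and at least half of the vertices of $J$ have at least $\la$ neighbours in $B$. Let $H$ consist of exactly $\la$ edges from each such vertex to $B$. Then $e(H)\ge\la|J|/2$ and $c_\la\le5K|J|$, so we have a $(\la_0,2)$-system.

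Now apply Lemma~\ref{step} repeatedly, at the scales $\la_i=2^{i/100}\la_0$. Since $\sum_i107/\la_i<1/4$, the parameter $\rho$ stays above $3/2$. Any such system has an edge and hence a cycle, so $\la_i^{100}<e(H)\le n^2$. The process therefore stops, and it can only stop with the required cycle.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{link}]
Suppose that both conclusions fail. We shall construct smaller and smaller subsets of $B$, and record the times at which the neighbours of a vertex $p\in I$ drop out of them. Unless $p$ belongs to one of $\alpha(n)$ small bad sets, these times will be so far apart that there is no room for them.

Put $m=\alpha(n)$ and $u=s/m=100m\sigma kg$. Start with $I_0=I$ and $X_0=B$. Suppose that we have sets $I_t\subseteq I$ and $X_t\subseteq B$ with $|N(p)\setminus X_t|\le s$ for all $p\in I_t$. For each $i$, take a maximal family of disjoint cycles of length at least $g$ in $\Gamma_i[I_t\cup B]$. As (ii) fails, the set $J$ of its vertices in $I$ satisfies
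\[
2s|J|\le|N(J)|\le|X_t|+s|J|,
\]
so $|J|\le|X_t|/s$. Let $J_t\subseteq I$ and $X_{t+1}\subseteq B$ be the sets of vertices covered by these $k$ families, and let
\[
I_{t+1}=\{p\in I_t\setminus J_t:|N(p)\setminus X_{t+1}|\le s\}.
\]
Both $J_t$ and $X_{t+1}$ have size at most $k|X_t|/s\le|X_t|/(100\sigma)$. Hence $|X_t|\le2^{-t}|B|$, and the set $I^*=I\setminus\bigcup_tJ_t$ has size at least $|I|/2$. Also $X_n=\varnothing$, so $I_n=\varnothing$ because (i) fails.

For $p\in I^*$, let $x_0(p)<n$ be the last $t$ with $p\in I_t$. Then $p$ has more than $s=mu$ neighbours outside $X_{x_0(p)+1}$. Define the \emph{date} of such a neighbour to be the last $t\le x_0(p)$ for which it lies in $X_t$. For $1\le a\le m$, let $x_a(p)$ be the $au$-th largest of these dates, counted with multiplicity. Thus $x_0(p)\ge x_1(p)\ge\dots\ge x_m(p)\ge0$, and at least $u$ neighbours have their date in $[x_a(p),x_{a-1}(p)]$.

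\begin{claim}\label{stab}
Fix $1\le a\le m$ and integers $x,r\ge0$. At most $2^{1-x}|I|/(100m)$ vertices $p\in I^*$ satisfy $x_a(p)=x$ and $x_{a-1}(p)\le r\le x_0(p)$.
\end{claim}

\begin{poc}
Let $P$ be the set of these vertices, and let $Z=\big(\bigcup_{t\ge x}X_t\big)\setminus X_{r+1}$. Then $P\subseteq I_r\setminus J_r$ and $|Z|\le2^{1-x}|B|$. For $p\in P$, a neighbour with date in $[x,x_{a-1}(p)]$ is not in $X_{r+1}$, because $x_{a-1}(p)<r+1\le x_0(p)+1$. So $p$ has at least $u$ neighbours in $Z$. By the maximality of the families chosen at time $r$, no $\Gamma_i[P\cup Z]$ has a cycle of length at least $g$. Counting edges with Theorem~\ref{EG} gives $u|P|\le kg(|P|+|Z|)/2$. Hence $|P|\le kg|Z|/u\le2^{1-x}|I|/(100m)$.
\end{poc}

Call $p\in I^*$ \emph{$a$-good} if $A_a(x_a(p))\le x_0(p)+1$. Every vertex of $I^*$ is $0$-good. For $1\le a\le m$, the $a$-th bad set consists of the vertices that are $(a-1)$-good but not $a$-good.

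Let $p$ lie in this set, and write $x=x_a(p)$ and $r_l=A_{a-1}^{(l)}(x)$. We have $r_0\le x_{a-1}(p)$ and $r_{x+2}=A_a(x)>x_{a-1}(p)$. So there is $l\in\{1,\dots,x+2\}$ with $r_{l-1}\le x_{a-1}(p)<r_l$. Since $p$ is $(a-1)$-good,
\[
r_l=A_{a-1}(r_{l-1})\le A_{a-1}(x_{a-1}(p))\le x_0(p)+1.
\]
Thus $p$ is counted in Claim~\ref{stab} with $r=r_l-1$. Given $a$ and $x$, there are only $x+2$ possible values of this $r$. So the $a$-th bad set has size at most
\[
\sum_{x\ge0}(x+2)2^{1-x}\frac{|I|}{100m}=\frac{12|I|}{100m}.
\]
The $m$ bad sets therefore do not cover $I^*$, and some $p$ is $m$-good. But then $A_m(0)\le x_0(p)+1\le n$, contrary to the definition of $m=\alpha(n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{step}]
We first put the hubs of low degree on the cycles and merge short cycles. If few short cycles are left, then we already have a system at the next scale. Otherwise we keep only short cycles and hubs, and apply Lemma~\ref{link}. Put $\la'=2^{1/100}\la$ and
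\[
L=\la^{101},\qquad \La=\la^{100},\qquad w=\la^{99},\qquad D=\la^{96},\qquad \mu=\la^{80}.
\]

Let $(\cC,B,H)$ be the given system. Repeatedly delete any cycle whose degree sum in $H$ is less than $\La$, and any hub of degree less than $\mu$. This does not decrease $e(H)-\rho c_\la$, so we still have a $(\la,\rho)$-system. Now set $\omega(v)=\deg_H(v)$ and $W=2e(H)$. These values stay fixed for the rest of the proof, while $H$ loses the edges at all vertices that we remove. A cycle is \emph{short} if its weight is less than $L$, and a hub is \emph{light} if its weight is at most $D$.

\begin{claim}\label{absorb}
At a loss of at most $2W/\la$ edges of $H$, we can put some light hubs on the cycles and delete the other light hubs, so that every cycle still has weight at least $\La$ and the number of short cycles does not increase.
\end{claim}

\begin{poc}
Use Proposition~\ref{arcs} with $L$ and $w_1=\mu/\la$, so that $q\le9\la^{22}$. Suppose that $x$ edges of $H$ join light hubs to the current cycles. At least $x/\la$ of them have distinct ends on the cycles. Take a random selection, and form the bipartite multigraph of these edges between the light hubs and the selected arcs. In expectation it has at least $x/(\la q)$ edges and at most $W/\mu+2W/(w_1q)$ vertices. If $x>W/\la$, then the first number is larger. So some selection gives a circuit whose nodes are alternately light hubs and arcs. Splice it, and move its hubs from $B$ to $S$.

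Each arc loses weight at most $w_1$, and each hub brings weight at least $\mu$. So in case (a) of Proposition~\ref{splice} the new cycle is at least as heavy as each old one, and in case (b) no new cycle is short. Repeat until $x\le W/\la$, and delete the remaining light hubs. There were at most $W/\mu$ hubs, so the splicings removed weight at most $w_1W/\mu=W/\la$.
\end{poc}

All vertices on the cycles have weight at most $D=\La/\la^4$. Apply Lemma~\ref{merge} to $H[S]$, and then delete from $H$ every edge that joins a short cycle to another cycle. The degree conditions of a system still hold, and now $|B|\le W/D$.

Altogether we have lost at most $40W/\la$ edges. Neither $K|S|+\mu|B|$ nor the number of short cycles has increased, and at most $W/L$ cycles are not short. So the cost has increased by at most $W/\la$. Put $\rho_1=(1-100/\la)\rho\in[1,2]$. When we fixed the weights, we had $e(H)-\rho_1c_\la>50W/\la$. Hence now
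\begin{equation}\label{surplus}
e(H)-\rho_1c_\la>8W/\la.
\end{equation}
For a short cycle $C$, let $e(C)$ be the number of edges of $H$ that meet it. Each of them has both ends on $C$ or ends at a hub. Delete every short cycle with $e(C)\le\rho_1(K|C|+\La)$, which preserves~\eqref{surplus}. Let $I$ be the set of remaining short cycles, so that
\begin{equation}\label{piece}
\rho_1(K|C|+\La)<e(C)<L\qquad\text{for all }C\in I.
\end{equation}

If $|I|\le W/L$, then $c_{\la'}-c_\la\le\La|\cC|+\mu|B|\le3W/\la$. By~\eqref{surplus} we have a $(\la',\rho_1)$-system, and we are done. So assume that $|I|>W/L$, which gives $|B|\le\la^5|I|$.

We shall join cycles of $I$ through hubs. To respect the degree condition, we must give up the edges of $H$ at the hubs that we use, so we take these hubs from one colour class. Colour $B$ with $\lceil\la^4\rceil$ colours. A cycle $C\in I$ \emph{accepts} a colour if at most $2w$ edges of $H$ join $C$ to hubs of that colour. A hub is \emph{major} for $C$ if more than $w$ edges of $H$ join it to $C$. There are at most $\la^2$ such hubs. An edge of $H$ from $C$ to a hub is \emph{wasted} if the hub is not major for $C$ and its colour is not accepted by $C$.

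\begin{claim}
For some colouring, at least half of the cycles in $I$ have at most $2w$ wasted edges.
\end{claim}

\begin{poc}
Colour uniformly at random. If an edge from $C$ to a hub $b$ is wasted, then the other hubs of the same colour as $b$ send more than $w$ edges to $C$. By Markov's inequality this has probability at most $L/(\la^4w)=\la^{-2}$. So $C$ has at most $L/\la^2=w$ wasted edges in expectation, and at most $2w$ with probability at least $1/2$.
\end{poc}

Fix such a colouring and keep only these cycles in $I$. Now $|B|\le2\la^5|I|$. By Proposition~\ref{arcs}, and since $D\le w$, we can partition each $C\in I$ into at most $2\la^2$ arcs of weight at most $w$. Number the arcs of each cycle, and number the hubs adjacent in $H$ to each of its vertices. For every triple $(a,i,c)$ define a bipartite graph $\Gamma_{a,i,c}$ with parts $I$ and $B$, in which $C$ is joined to $b$ if
\begin{itemize}
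\item $b$ has colour $c$ and $C$ accepts $c$, and
\item $b$ is the $i$-th hub of some vertex on the $a$-th arc of $C$.
\end{itemize}
We need at most $4\la^7$ triples. In the union of these graphs, $N(C)$ consists of all hubs of accepted colours that send an edge of $H$ to $C$. Apply Lemma~\ref{link} with $\sigma=\lceil2\la^5\rceil$ and $g=4$. Since $\la\ge10^6\alpha(n)$, we have $s\le\la^{15}$.

\medskip\noindent\textbf{Case 1: conclusion (ii) holds, in $\Gamma_{a,i,c}$.}
Distinct neighbours of $C$ in this graph come from distinct vertices of the $a$-th arc of $C$. So each cycle of the family gives a circuit, and splicing it joins at least two members of $J$, and equally many hubs of colour $c$, into a single cycle. Let $\cC'$ consist of the cycles so obtained. Let $B'$ consist of the hubs not of colour $c$ that lie in $N(J)$ or are major for a member of $J$. Then $|B'|\le3\la^{15}|J|$. Let $H'$ be the restriction of $H$ to the vertices of $\cC'$ and $B'$, without the edges at hubs of colour $c$.

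The degree conditions hold for $H'$. Each $C\in J$ contributes at least $e(C)-5w$ edges to $H'$: it loses at most $w$ edges in the splicing, at most $2w$ edges to colour $c$, and at most $2w$ wasted edges. On the other hand, the new cost at scale $\la'$ is at most
\[
\sum_{C\in J}\big(K(|C|+1)+\La+6\mu\la^{15}\big)\le\sum_{C\in J}(K|C|+\La+2w).
\]
By~\eqref{piece} and $w=\La/\la$, the triple $(\cC',B',H')$ is a $(\la',(1-7/\la)\rho_1)$-system. This suffices, as $(1-7/\la)\rho_1\ge(1-107/\la)\rho$.

\medskip\noindent\textbf{Case 2: some $C\in I$ has $|N(C)|\le\la^{15}$.}
Let $B'$ consist of $N(C)$ and the major hubs of $C$, so that $|B'|\le2\la^{15}$. The restriction of $H$ to $V(C)\cup B'$ has at least $e(C)-2w$ edges. Weight its vertices by their degrees in it, so that the total weight is less than $2L$. Take the hubs of $B'$ one at a time. If a hub has fewer than $\la^{60}$ neighbours on the current cycle, discard it. Otherwise some gap between two consecutive neighbours has weight at most $2L/\la^{60}\le\la^{60}$, and we replace this gap by the hub. In total we lose at most $2\la^{75}\le w$ edges. The final cycle has at most $|C|+2\la^{15}$ vertices. By~\eqref{piece}, they span at least $K|C|+\La-3w\ge K(|C|+2\la^{15})$ edges.
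\end{proof}

\section{Dense graphs with few chords}\label{sec:lower}
In this section we construct the graphs of Theorem~\ref{thm:lower}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The graph is built in rounds, and the hubs of each round are far fewer than those of the round before. The length of a path splits the rounds into early and late ones. Early rounds give few chords because they are random. Late rounds give few chords because the vertices that are still waiting for edges are spread out along the path.

Let $R$ be the least power of two with $R\ge12h^3$, and put $\Delta_t=2^{R^t}$, so that $\Delta_{t+1}=\Delta_t^R$. The number $T$ of rounds will depend only on $h$. Let $N$ be a multiple of $\Delta_{T+1}$, and put $N_t=N/\Delta_t$ for $1\le t\le T+1$. Take disjoint sets $V_0,V_1,\dots,V_T$ of sizes $N,N_1,\dots,N_T$. There are at most $2N$ vertices in all.

In \emph{round} $t$ we are given a possibly empty \emph{batch} $X\subseteq V_0$. Each vertex of $X$ in turn is joined to a uniformly random vertex of $V_t$ among those whose current degree is less than $2\Delta_t$. At least $N_t/2$ vertices are always available. Let $G_t$ be the graph after round $t$, where $G_0$ has no edges.

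Call a set \emph{$r$-separated} if any two of its vertices are at distance at least $r$. The batches are chosen by the following procedure $\Build(X,k,r)$, where $1\le k\le h$ and $r\in\{1,2,4,\dots,R\}$.
\begin{itemize}
\item If $r<R$ and $t$ rounds have been completed, partition $X$ into $\Delta_{t+2}$ possibly empty sets $X_i$ that are $2r$-separated in $G_t$. Call $\Build(X_i,k,2r)$ for each $i$ in turn.
\item If $r=R$, perform the next round with batch $X$. Then, if $k<h$, call $\Build(X,k+1,1)$.
\end{itemize}
We run $\Build(V_0,1,1)$. A call $\Build(X,k,r)$ gives every vertex of $X$ its edges number $k,\dots,h$, and creates no other edges. The required partitions can be found greedily, since fewer than $(2\Delta_t)^R\le\Delta_{t+2}$ vertices lie within distance $R-1$ of any vertex of $G_t$. The number $T$ of rounds depends neither on $N$ nor on the random choices. The final graph $G_T$ is bipartite and has $hN$ edges.

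\begin{claim}\label{separated}
When $\Build(X,k,r)$ is called, $X$ is $r$-separated in the current graph.
\end{claim}

\begin{poc}
This is trivial for $r=1$. Suppose that it holds for a call $\Build(X,k,r)$ with $r<R$, made after $t$ rounds. Consider a path between two vertices of $X_i$ at the moment when $\Build(X_i,k,2r)$ is called. If it lies in $G_t$, then it has length at least $2r$. Every edge outside $G_t$ joins $X\setminus X_i$ to a vertex that is isolated in $G_t$. So otherwise the path begins and ends with paths of $G_t$ between $X_i$ and $X\setminus X_i$, and each of these has length at least $r$.
\end{poc}

For $1\le s\le RN_1$, let $j(s)$ be the largest $j\le T+1$ with $s\le RN_j$. Put $\eta=1/(2h)$.

\begin{claim}\label{early}
With positive probability, for every $1\le s\le RN_1$, every set of $s$ vertices spans at most $(1+\eta)s$ edges of $G_{j(s)-1}$.
\end{claim}

\begin{poc}
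Fix $s$ and write $j=j(s)$. We may assume that $j\ge2$. Fix a set $S$ of size $s$. Whatever the history, an edge drawn in one of the first $j-1$ rounds has its random end in $S$ with probability at most
\[
p=\frac{2s}{N_{j-1}}\le\frac{2R\Delta_{j-1}}{\Delta_j}\le\Delta_{j-1}^{-4h}.
\]
The vertices of $S\cap V_0$ draw at most $hs$ edges, which are indexed by the pairs $(v,k)$ with $v\in S\cap V_0$ and $k\le h$. Take a union bound over subsets of these pairs and over $S$. The probability of failure for this $s$ is at most
\[
\Big(\frac{2eN}{s}\Big)^s2^{hs}p^{(1+\eta)s}=\big(4e\,2^h\Delta_{j-1}p^\eta\big)^s\le\Big(\frac{2^{h+4}}{\Delta_{j-1}}\Big)^s\le4^{-s}.
\]
These bounds sum to less than $1$.
\end{poc}

Fix an outcome as in Claim~\ref{early}, and let $P$ be a path of $G_T$ with $s$ vertices. We show that $V(P)$ spans at most $(1+2\eta)s$ edges. It then follows that every cycle $C$ has at most $|C|/h$ chords. Since $V_0$ is independent, $s\le2\sum_{t\le T}N_t+1\le RN_1$. Put $j=j(s)$. If $j=T+1$, then we are done, so assume that $j\le T$. Call a vertex of $V_0$ \emph{waiting} if its degree in $G_{j-1}$ is less than $h$.

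\begin{claim}\label{late}
At most $6hs/R$ vertices of $P$ are waiting.
\end{claim}

\begin{poc}
Remove from $P$ its vertices in $V_{j+1}\cup\dots\cup V_T$. This leaves at most $2N_{j+1}\le2s/R$ subpaths, all of which lie in $G_j$. A vertex of degree at most one in $G_j$ is an end of its subpath, so at most $4s/R$ waiting vertices of $P$ have such a degree.

Fix $2\le k\le h$, and let $v$ be a waiting vertex of degree $k$ in $G_j$. It received its $k$-th edge in a round $t\le j$, which was the first round of a call $\Build(X,k,R)$ with $v\in X$. This call also gives $v$ its last edge, so it includes round $j$. Distinct calls with parameters $(k,R)$ occupy disjoint intervals of rounds. Hence $X$ and $t$ are the same for all such $v$.

At most $4s/R$ vertices are the first or last vertex of $X$ on their subpath. Suppose that $v$ lies on $P$ and is not one of them. Only one edge of $G_j$ at $v$ lies outside $G_{t-1}$. So we can leave $v$ along its subpath by an edge of $G_{t-1}$, and continue to the next vertex of $X$. Every edge of rounds $t,\dots,j$ joins $X$ to a vertex that is isolated in $G_{t-1}$, so this whole stretch lies in $G_{t-1}$. By Claim~\ref{separated}, it has length at least $R$. There are at most $s/R$ such stretches, and each has two ends. So each $k$ accounts for at most $6s/R$ waiting vertices.
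\end{poc}

Every edge outside $G_{j-1}$ meets a waiting vertex. By Claim~\ref{late}, $V(P)$ spans at most $6h^2s/R\le\eta s$ such edges. With Claim~\ref{early}, this gives the required bound. It remains to estimate how large $N$ has to be. The pair $(k,r)$ takes $Q=h(1+\log_2R)=O(h\log h)$ values.

\begin{claim}
We have $\Delta_{T+1}\le A_{2Q+3}(0)$.
\end{claim}

\begin{poc}
Give the pairs $(k,r)$ the heights $Q,\dots,1$ in lexicographic order, so that a call of height $i+1$ directly makes only calls of height $i$. We show by induction that, for $x\ge R$, a call of height $i$ which starts after at most $x$ rounds ends after at most $A_{2i+1}(x)$ rounds in total. For $i=1$ this is clear. For the induction step, put $l=2i+1\ge3$ and $y=A_{l+1}(x)$. Since $x\ge R$,
\[
\Delta_{x+2}\le2^{x^{x+2}}\le A_2^{(3)}(x)\le A_3(x)\le y.
\]
A call of height $i+1$ consists of at most $y$ calls of height $i$, or of one round and one such call. So it ends after at most $A_l^{(y)}(x)\le A_{l+1}(y)\le A_{l+2}(x)$ rounds.

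Thus $T\le A_{2Q+1}(R)$. Using $R\le2^{2Q+2}\le A_{2Q+2}(0)$, we obtain
\[
\Delta_{T+1}\le A_3(A_{2Q+1}(R))\le A_{2Q+2}(R)\le A_{2Q+3}(0).\qedhere
\]
\end{poc}

If $C_0$ is large enough, then $\alpha(n)>2Q+4$, and so $n\ge A_{2Q+4}(0)\ge2\Delta_{T+1}$. We may therefore choose $N$ between $n/4$ and $n/2$. Adding isolated vertices to $G_T$ gives the required graph on $n$ vertices.
\end{proof}

\end{document}
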